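\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[The Cauchy transform and the Loewner energy]
{The Cauchy transform and the Loewner energy\\ of Weil--Petersson curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weil--Petersson curves are the Jordan curves of finite Loewner energy. We prove that this energy is a Fredholm determinant of the Cauchy transform: it equals $12\log\det(I+A^*A)$ for the Kerzman--Stein operator $A$. Consequently, it is at most $6/\pi^2$ times the excess of the M\"obius energy over that of the circle, and this constant is best possible. The reverse inequality holds up to a logarithmic factor, which cannot be removed. We also find the optimal growth of the $L_2$-norm of the Cauchy transform in terms of the Loewner energy. Finally, the Loewner energy of a curve through $\infty$ is comparable, with absolute constants, to the sum of the squares of its $\beta$-numbers.
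\end{abstract}

\maketitle

\section{Introduction}\label{1}

The integrable Teichm\"uller space $T_2$, developed by Cui \cite{Cu}, Takhtajan and Teo \cite{TT}, and Shen \cite{Sh}, parametrizes the Weil--Petersson curves up to M\"obius transformations. Its Weil--Petersson metric has a global K\"ahler potential, which Wang \cite{Wa} identified, up to a constant factor, with the Loewner energy $I^L(\Gamma)$ of the curve $\Gamma$. In this paper, we compute this energy from the Cauchy transform on $\Gamma$ and compare it sharply with quantities that measure the shape of $\Gamma$ directly.

Our starting point is the work of Matsuzaki \cite{Ma}. He expressed the Cauchy projections of Besov functions on $p$-Weil--Petersson curves by the derivative of a biholomorphic map on $T_p\times T_p$. This gives their boundedness and holomorphic dependence, with norms controlled by those of composition operators. Related results for chord-arc curves are in \cite{LSY,WZ}. It is natural to ask how large the Cauchy transform can be in terms of the position of $\Gamma$ in the Teichm\"uller space, and conversely, how much of that position the transform records. We study these questions for $p=2$ and for the transform acting on $L_2(\Gamma)$.

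They are tied to a problem of Bishop. He proved in \cite{Bi1} that $I^L(\Gamma)$ is finite if and only if the M\"obius energy $E(\Gamma)$ is finite, and if and only if the $\beta$-numbers of $\Gamma$ are square summable, among many other equivalent conditions. These are statements about finiteness. In the longer preprint version \cite{Bi0}, he asked for formulas that relate such geometric quantities to the Loewner energy. Exact expressions for $I^L$ are known in terms of the Grunsky operator \cite{TT}, Coulomb gases \cite{Jo}, and renormalized volume \cite{BBVW,Mar}. To our knowledge, no sharp comparison with the M\"obius energy or the $\beta$-numbers has been available.

Let $P_\Gamma^\pm$ be the Cauchy projections on $L_2(\Gamma)$ for a chord-arc curve $\Gamma$. The Kerzman--Stein operator $A_\Gamma=P_\Gamma^+-(P_\Gamma^+)^*$ measures their failure to be orthogonal. Our first result is the following identity, proved in Section \ref{4}.

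\begin{theorem}\label{theorem10}
Every chord-arc curve $\Gamma$ satisfies
$$
I^L(\Gamma)=12\log\det(I+A_\Gamma^*A_\Gamma).
$$
Both sides are finite precisely when $\Gamma$ is a Weil--Petersson curve.
\end{theorem}

Barrett and Bolt \cite{BB} observed that the Hilbert--Schmidt norm of $A_\Gamma$ is given by the M\"obius energy. Thus the two energies are the logarithmic determinant and the trace associated with one operator. This leads to the first inequality below. Here and throughout, $C$ denotes a positive absolute constant.

\begin{theorem}\label{theorem20}
Every chord-arc curve $\Gamma$ satisfies
$$
I^L(\Gamma)\ \leq\ \frac{6}{\pi^2}\,(E(\Gamma)-4)\ \leq\ C\,I^L(\Gamma)\log(2+I^L(\Gamma)).
$$
The constant $6/\pi^2$ in the first inequality cannot be lowered, and circles are the only curves of finite energy for which equality holds there. The logarithm in the second inequality cannot be replaced by a function of smaller order.
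\end{theorem}

In particular, although the two energies are finite for the same curves, they are not comparable. For the Cauchy projections themselves, we obtain the Calder\'on theorem on Weil--Petersson curves with optimal bounds.

\begin{theorem}\label{theorem30}
The norms of the Cauchy projections on $L_2(\Gamma)$ for a Weil--Petersson curve $\Gamma$ satisfy
$$
\Vert P_\Gamma^\pm\Vert\leq \min\left\{e^{I^L(\Gamma)/96},\ 1+C\sqrt{I^L(\Gamma)}\right\}.
$$
The constant $1/96$ is best possible as $I^L(\Gamma)\to0$, and the order $\sqrt{I^L(\Gamma)}$ is best possible as $I^L(\Gamma)\to\infty$.
\end{theorem}

In contrast to the M\"obius energy, the $\beta$-numbers of Jones \cite{Jn} determine the size of the Loewner energy with no loss.

\begin{theorem}\label{theorem40}
Every Jordan curve $\Gamma$ through $\infty$ satisfies
$$
C^{-1}\sum_Q\beta_\Gamma(Q)^2\leq I^L(\Gamma)\leq C\sum_Q\beta_\Gamma(Q)^2,
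$$
where the sums are over all dyadic squares.
\end{theorem}

The constant does not depend on the quasicircle constant of $\Gamma$. Theorems \ref{theorem10}, \ref{theorem20}, and \ref{theorem40} answer Bishop's question for the M\"obius energy and the $\beta$-numbers. We do not treat the part of his question that concerns minimal surfaces.

For Theorem \ref{theorem10}, we represent $A_\Gamma$ in Section \ref{3} by an antisymmetric analogue of the Grunsky matrix. Its finite determinants are the partition functions of a Coulomb gas on $\Gamma$, whose asymptotics were found by Johansson \cite{Jo}. His theorem is the closest earlier result to our identity. We give a direct derivation by Schur functions, in the manner of Bump and Diaconis \cite{BD}.

The determinant alone gives only exponential upper bounds for $E(\Gamma)$ and $\Vert P_\Gamma^\pm\Vert$. To reach the optimal orders, we use the observation of Viklund and Wang \cite{VW} that $\Gamma$ is a flow line of a unit vector field whose Dirichlet integral is $\pi I^L(\Gamma)$. In Section \ref{5}, the Stokes theorem applied to this field controls the length and the flatness of $\Gamma$ in every square. Section \ref{6} sums these local estimates. Section \ref{7} bounds $I^L$ by the $\beta$-numbers through the Dirichlet principle, and Section \ref{8} gives the extremal examples.

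\section{Weil--Petersson curves and their energies}\label{2}

In this section, we fix the definitions and collect the known results that we use. The notation $X\lesssim Y$ means $X\leq CY$, and $X\asymp Y$ means that this holds in both directions. We write $|\sigma|$ for the length of a subset $\sigma$ of a curve, and $dm$ for area measure.

An oriented Jordan curve $\Gamma$ in the Riemann sphere has a left domain $\Omega^+$ and a right domain $\Omega^-$. It is a \emph{chord-arc curve} if the shorter arc between any two of its finite points has length at most a fixed multiple of their distance. This property is M\"obius invariant. We denote the unit tangent by $T$.

\begin{definition}
Suppose that $\infty\in\Gamma$, and let $h^\pm:\Omega^\pm\to\mathbb H^\pm$ be conformal maps onto the upper and lower half-planes that fix $\infty$. The \emph{Loewner energy} of $\Gamma$ is
\begin{equation}\label{energy}
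I^L(\Gamma)=\frac1\pi\int_{\Omega^+}|\nabla\arg (h^+)'|^2dm+\frac1\pi\int_{\Omega^-}|\nabla\arg (h^-)'|^2dm .
\end{equation}
For any other Jordan curve, we first move one of its points to $\infty$ by a M\"obius transformation.
\end{definition}

For a bounded operator $X$ on a Hilbert space, let
$$
s_n(X)=\sup_{\dim F=n}\ \min_{x\in F,\ \Vert x\Vert=1}\Vert Xx\Vert\qquad(n\geq1)
$$
be its singular values. We put $\det(I\pm X^*X)=\prod_n(1\pm s_n(X)^2)$, allowing the values $\infty$ and $0$. The Hilbert--Schmidt norm is denoted by $\Vert X\Vert_{\rm HS}$.

If $\Gamma$ is bounded, we rescale it so that a conformal map of $\{|w|>1\}$ onto its exterior has the form $g(w)=w+O(1)$. The \emph{Grunsky matrix} $G=(\sqrt{kl}\,a_{kl})_{k,l\geq1}$ is defined by
\begin{equation}\label{grunsky}
\log\frac{g(z)-g(w)}{z-w}=-\sum_{k,l\geq1}a_{kl}z^{-k}w^{-l}.
\end{equation}
It is symmetric and $\Vert G\Vert\leq1$, with strict inequality for quasicircles.

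The following facts are due to Takhtajan and Teo \cite{TT} and Wang \cite{Wa}; see also \cite{Sh,VW}. That a Jordan curve with finite integral \eqref{energy} is a quasicircle follows from \cite{BP}.

\begin{proposition}\label{known}
The Loewner energy is well defined and M\"obius invariant. It is finite exactly for Weil--Petersson curves, and these are chord-arc curves. For a bounded quasicircle,
\begin{equation}\label{TT}
I^L(\Gamma)=-12\log\det(I-G^*G).
\end{equation}
\end{proposition}

\begin{definition}
For distinct points $z,w$ of a chord-arc curve $\Gamma$, the \emph{conformal angle} $\theta(z,w)$ is given by $e^{i\theta}=T(z)T(w)(\bar w-\bar z)/(w-z)$. The \emph{M\"obius energy} of $\Gamma$ is
\begin{equation}\label{cosine}
E(\Gamma)=4+\int_\Gamma\int_\Gamma\frac{1-\cos\theta(z,w)}{|z-w|^2}\,|dz||dw|.
\end{equation}
\end{definition}

For smooth closed curves, \eqref{cosine} is the Doyle--Schramm formula (see \cite{KuS}) for the energy
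$$
\int_\Gamma\int_\Gamma\left(\frac1{|z-w|^2}-\frac1{d_\Gamma(z,w)^2}\right)|dz||dw|
$$
of O'Hara \cite{OH} and Freedman, He, and Wang \cite{FHW}, where $d_\Gamma$ is the distance along $\Gamma$.

\begin{definition}
For a dyadic square $Q$ of side length $\ell(Q)$, let $3Q$ be the open concentric square of side length $3\ell(Q)$. The \emph{$\beta$-number} of a set $\Gamma$ is
$$
\beta_\Gamma(Q)=\frac1{\ell(Q)}\inf_L\ \sup_{z\in\Gamma\cap3Q}{\rm dist}(z,L),
$$
where $L$ runs over all lines. It is $0$ if $\Gamma\cap3Q$ is empty.
\end{definition}

We need Bishop's refinement \cite{Bi2} of the traveling salesman theorem. The use of open or closed triples is immaterial here, as is seen by passing to the parent of each square.

\begin{proposition}\label{TST}
Every Jordan arc $\sigma\subset\mathbb C$ with endpoints $a$ and $b$ satisfies
$$
|\sigma|-|a-b|\lesssim\sum_Q\beta_\sigma(Q)^2\ell(Q).
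$$
\end{proposition}

\section{The Cauchy transform and the Kerzman--Stein operator}\label{3}

We represent the Cauchy projections by a matrix made from the conformal map $g$. Throughout this section, $\Gamma$ is a chord-arc curve.

\begin{definition}
The \emph{Cauchy transform} and the \emph{Cauchy projections} are
$$
(\mathcal H_\Gamma u)(z)={\rm p.v.}\,\frac1\pi\int_\Gamma\frac{u(w)}{z-w}\,dw,\qquad P_\Gamma^\pm=\frac12(I\pm i\mathcal H_\Gamma).
$$
The \emph{Kerzman--Stein operator} \cite{KS} is $A_\Gamma=P_\Gamma^+-(P_\Gamma^+)^*$.
\end{definition}

These operators are bounded on $L_2(\Gamma)$ by David's theorem \cite{Da}. By the Plemelj formula, $P_\Gamma^+u$ is the boundary function from $\Omega^+$ of $\frac1{2\pi i}\int_\Gamma u(w)(w-z)^{-1}dw$.

For a M\"obius transformation $\gamma(z)=(az+b)/(cz+d)$ with $ad-bc=1$, the unitary map $u\mapsto(u\circ\gamma)/(cz+d)$ conjugates $\mathcal H_{\gamma(\Gamma)}$ to $\mathcal H_\Gamma$. Reversing the orientation exchanges $P_\Gamma^+$ and $P_\Gamma^-$ and changes the sign of $A_\Gamma$. Hence the singular values of $A_\Gamma$ are M\"obius invariant.

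Off the diagonal, $A_\Gamma$ has the kernel
\begin{equation}\label{kernel}
A(z,w)=\frac1{2\pi i}\left(\frac{T(w)}{w-z}-\frac{\overline{T(z)}}{\bar w-\bar z}\right),\qquad
|A(z,w)|=\frac{|e^{i\theta(z,w)}-1|}{2\pi|z-w|}.
\end{equation}
If this kernel is square integrable, the principal value is an ordinary integral and $A_\Gamma$ is a Hilbert--Schmidt operator. Conversely, the kernel of a Hilbert--Schmidt operator is determined by testing against pairs of functions with disjoint supports. We thus recover the formula of \cite{BB}, with both sides possibly infinite:
\begin{equation}\label{HS}
\Vert A_\Gamma\Vert_{\rm HS}^2=\frac{E(\Gamma)-4}{2\pi^2}.
\end{equation}

For the rest of this section, let $\Gamma$ be bounded and positively oriented, with $g$ as in \eqref{grunsky}. We define a matrix $B=(b_{jk})_{j,k\geq0}$ by
\begin{equation}\label{fermion}
\frac{\sqrt{g'(z)}\sqrt{g'(w)}}{g(z)-g(w)}-\frac1{z-w}=\sum_{j,k\geq0}b_{jk}z^{-j-1}w^{-k-1}\qquad(|z|,|w|>1),
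\end{equation}
where $\sqrt{g'(\infty)}=1$. This expansion exists because the left side equals $(e^\Phi-1)/(z-w)$ with
\begin{equation}\label{Phi}
\Phi=-\frac12\sum_{k,l\geq1}a_{kl}(z^{-k}-w^{-k})(z^{-l}-w^{-l}).
\end{equation}
Clearly, $b_{jk}=-b_{kj}$.

Let $F_j$ be the monic polynomial of degree $j$ determined by
$$
\frac{\sqrt{g'(z)}}{g(z)-\zeta}=\sum_{j\geq0}F_j(\zeta)z^{-j-1}
$$
for large $z$. These are generalized Faber polynomials. Putting $\zeta=g(w)$ and comparing with \eqref{fermion}, we have
\begin{equation}\label{faber}
e_j(w):=\sqrt{g'(w)}\,F_j(g(w))=w^j+\sum_{k\geq0}b_{jk}w^{-k-1}.
\end{equation}

\begin{proposition}\label{matrix}
The matrix $B$ is bounded on $\ell_2$, and $P_\Gamma^+$ is unitarily equivalent to
$\left(\begin{smallmatrix}I&0\\ B^t&0\end{smallmatrix}\right)$. Consequently,
$$
\Vert A_\Gamma\Vert=\Vert B\Vert,\qquad \Vert A_\Gamma\Vert_{\rm HS}^2=2\Vert B\Vert_{\rm HS}^2,\qquad \Vert P_\Gamma^\pm\Vert^2=1+\Vert B\Vert^2,
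$$
and $\det(I+A_\Gamma^*A_\Gamma)=\det(I+B^*B)^2$.
\end{proposition}

\begin{proof}
Since $\Gamma$ is rectifiable, $\sqrt{g'}$ belongs to the Hardy space $H_2$ of the exterior disk, and $Ju=(u\circ g)\sqrt{g'}$ defines a unitary map of $L_2(\Gamma)$ onto $L_2(\mathbb S)$, where $\mathbb S$ is the unit circle. Decompose $L_2(\mathbb S)=H_+\oplus H_-$ by the bases $\{w^j\}_{j\geq0}$ and $\{w^{-k-1}\}_{k\geq0}$, and put $P=JP_\Gamma^+J^{-1}$.

For $v\in H_-$ and $z\in\Omega^+$, we have
$$
\int_\Gamma\frac{(J^{-1}v)(\zeta)}{\zeta-z}\,d\zeta=\int_{\mathbb S}\frac{v(w)\sqrt{g'(w)}}{g(w)-z}\,dw=0,
$$
because the last integrand is in $H_1$ of the exterior disk and is $O(w^{-2})$ at $\infty$. Thus $P$ vanishes on $H_-$. Since $P_\Gamma^+$ fixes polynomials, $Pe_j=e_j$. By \eqref{faber}, $e_j-w^j\in H_-$, and hence $Pw^j=e_j$. This is the asserted matrix form. It gives
$$
P-P^*=\begin{pmatrix}0&-\overline B\\ B^t&0\end{pmatrix},\qquad I-P=\begin{pmatrix}0&0\\-B^t&I\end{pmatrix},
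$$
from which the remaining claims follow.
\end{proof}

The next lemma reduces our estimates to analytic curves.

\begin{lemma}\label{approx}
For $r>1$, let $B_r$ and $G_r$ be the matrices of the analytic curve $\Gamma_r=g(\{|w|=r\})$. Then $s_n(B_r)\leq s_n(B)$ and $s_n(G_r)\leq s_n(G)$, with convergence as $r\to1$. In particular, $I^L(\Gamma_r)\leq I^L(\Gamma)$ and $I^L(\Gamma_r)\to I^L(\Gamma)$.
\end{lemma}

\begin{proof}
The normalized map for $\Gamma_r$ is $g(rw)/r$. Its coefficients are $r^{-j-k-1}b_{jk}$ and $r^{-k-l}a_{kl}$. Hence each of $B_r$ and $G_r$ has the form $D_rXD_r$, where $X$ is the original matrix and $D_r$ is a diagonal contraction converging strongly to $I$. This proves the claims about the singular values. The last claim follows from \eqref{TT} and Fatou's lemma.
\end{proof}

\section{The determinant formula}\label{4}

We now relate the symmetric matrix $G$ to the antisymmetric matrix $B$.

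\begin{theorem}\label{boson}
For every bounded chord-arc curve,
$$
\det(I+B^*B)=\det(I-G^*G)^{-1/2}.
$$
\end{theorem}

\begin{proof}
By Lemma \ref{approx}, we may assume that $g$ is univalent in a neighborhood of $\{|w|\geq1\}$. Then the entries of $B$ and $G$ decay geometrically and $\Vert G\Vert<1$.

We use the normalized Lebesgue measure on $\mathbb S$. By \eqref{faber}, the Gram matrix of $e_0,e_1,\ldots$ is $I+BB^*$. Its leading $n\times n$ minor $Z_n$ therefore converges to $\det(I+B^*B)$. On the other hand, the Andr\'eief identity gives
$$
Z_n=\frac1{n!}\int_{\mathbb S^n}\big|\det(e_{j-1}(w_i))_{i,j=1}^n\big|^2 .
$$
Let $\Delta=\prod_{i<j}(w_j-w_i)$ and $p_k=\sum_iw_i^{-k}$. Since the $F_j$ are monic, \eqref{grunsky} yields
$$
\det(e_{j-1}(w_i))=\prod_i\sqrt{g'(w_i)}\ \prod_{i<j}(g(w_j)-g(w_i))=\tau\Delta,
$$
where
$$
\tau=\exp\Big(-\frac12\sum_{k,l\geq1}a_{kl}p_kp_l\Big).
$$

Regard $\tau$ as a formal series in the power sums $p_k$, and expand each homogeneous part in Schur functions: $\tau=\sum_\nu c_\nu S_\nu$. The coefficients $c_\nu$ do not depend on $n$. In $n$ variables, $\tau$ is holomorphic in $(w_1^{-1},\ldots,w_n^{-1})$ near the closed polydisk, so its homogeneous expansion converges uniformly on $\mathbb S^n$. The function $S_\nu$ vanishes if the partition $\nu$ has more than $n$ parts, and the remaining $S_\nu$ are orthonormal for the density $|\Delta|^2/n!$. Thus $Z_n$ is the sum of $|c_\nu|^2$ over the partitions with at most $n$ parts. It follows that
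$$
\det(I+B^*B)=\sum_\nu|c_\nu|^2=\Vert\tau\Vert^2,
$$
where the norm is that of the Hall inner product.

For this inner product, the monomials $\prod_kp_k^{m_k}$ are orthogonal and have squared norms $\prod_kk^{m_k}m_k!$ (see \cite[\S I.4]{Mac}). In the variables $x_k=p_k/\sqrt k$, it is therefore the inner product of the Bargmann--Fock space, and $\tau=\exp(-\frac12x^tGx)$.

Setting $x_k=0$ for $k>N$ is an orthogonal projection, and it replaces $G$ by its leading $N\times N$ block $G_N$. The Fock norm is invariant under unitary changes of these $N$ variables. By the Takagi factorization, such a change makes the symmetric matrix $G_N$ diagonal with entries $s_j(G_N)$. In one variable,
$$
\big\Vert e^{-sx^2/2}\big\Vert^2=\sum_{m\geq0}\frac{(2m)!}{(m!)^2}\Big(\frac s2\Big)^{2m}=(1-s^2)^{-1/2}.
$$
Hence the projection of $\tau$ has squared norm $\det(I-G_N^*G_N)^{-1/2}$. Letting $N\to\infty$ completes the proof.
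\end{proof}

Theorem \ref{theorem10} follows from Theorem \ref{boson}, Proposition \ref{matrix}, and \eqref{TT}, since both of its sides are M\"obius invariant.

\begin{remark}
Up to normalization, $Z_n$ is the partition function of the Coulomb gas on $\Gamma$ at inverse temperature $2$. For analytic curves, its limit can also be taken from \cite{Jo}. The argument above is an instance of the boson--fermion correspondence. Formula \eqref{TT} is the determinant of the Fredholm eigenvalues of $\Gamma$, which goes back to Schiffer \cite{Sc}. The advantage of $A_\Gamma$ for us is that $\log\det(I+A_\Gamma^*A_\Gamma)$ is bounded above by an explicit double integral.
\end{remark}

\begin{corollary}\label{explicit}
Every chord-arc curve satisfies
$$
I^L(\Gamma)\leq\frac6{\pi^2}(E(\Gamma)-4)\leq48\big(e^{I^L(\Gamma)/48}-1\big),\qquad \Vert P_\Gamma^\pm\Vert\leq e^{I^L(\Gamma)/96}.
$$
If $I^L(\Gamma)<\infty$, the first inequality is strict unless $\Gamma$ is a circle or a line.
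\end{corollary}

\begin{proof}
We may assume that $\Gamma$ is bounded. If $B$ is not a Hilbert--Schmidt operator, both energies are infinite. Otherwise, consider the antilinear map $x\mapsto B\bar x$. Its square is $-BB^*$ because $B^t=-B$. An antilinear map whose square is a negative scalar exists only in even dimensions, so the nonzero singular values of $B$ occur in pairs. Let $t_1\geq t_2\geq\cdots$ list one from each pair. Theorem \ref{theorem10}, Proposition \ref{matrix}, and \eqref{HS} give
$$
I^L(\Gamma)=48\sum_n\log(1+t_n^2),\qquad \frac6{\pi^2}(E(\Gamma)-4)=48\sum_nt_n^2,
$$
and $\Vert P_\Gamma^\pm\Vert^2=1+t_1^2$. The inequalities follow from $\log(1+t^2)\leq t^2$ and $1+\sum t_n^2\leq\prod(1+t_n^2)$. Equality in the first forces all $t_n$ to vanish, which means that $I^L(\Gamma)=0$.
\end{proof}

\section{The tangent field and local flatness}\label{5}

We derive geometric estimates at every location and scale from the Dirichlet integral \eqref{energy}. In this section, $\Gamma$ passes through $\infty$ and is analytic as a curve in the sphere. We write $\lambda=I^L(\Gamma)$.

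Put $\phi=-\arg(h^\pm)'$ on $\Omega^\pm$. From either side, $e^{i\phi}=T$ on $\Gamma$. With a suitable choice of branches, $\phi$ is thus a locally Lipschitz function on $\mathbb C$. This is the field used in \cite{VW}. The function $V=|\nabla\phi|$ satisfies $\Vert V\Vert_{L_2}^2=\pi\lambda$.

\begin{lemma}\label{trace}
For every Lipschitz function $u\geq0$ with compact support,
$$
\int_\Gamma u\,|dz|\leq\int_{\mathbb C}(|\nabla u|+uV)\,dm .
$$
\end{lemma}

\begin{proof}
By the Stokes theorem, the left side equals
$$
\int_\Gamma ue^{-i\phi}dz=2i\int_{\Omega^+}\bar\partial(ue^{-i\phi})\,dm .
$$
Since $u$ and $\phi$ are real, $2|\bar\partial u|=|\nabla u|$ and $2|\bar\partial\phi|=V$.
\end{proof}

Let $\mathcal Q$ be the family of dyadic squares $Q$ such that $3Q$ meets $\Gamma$. For each $Q\in\mathcal Q$, choose $z_Q\in\Gamma\cap3Q$, and let $D_Q$ be the open disk with center $z_Q$ and radius $5\ell(Q)$. Then $3Q\subset D_Q$. We set
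$$
m_Q=\ell(Q)^{-1/2}\Vert V\Vert_{L_{4/3}(3D_Q)},\qquad \omega_Q=e^{i\phi_Q},
$$
where $\phi_Q$ is the mean of $\phi$ over $3D_Q$.

Statement (3) below is a one-dimensional form of the height bound in regularity theory. It is here that we use the simplicity of $\Gamma$ to exclude several parallel strands.

\begin{lemma}\label{local}
There is an absolute constant $\varepsilon_0>0$ such that every $Q\in\mathcal Q$ has the following properties:
\begin{enumerate}
\item $|\Gamma\cap2D_Q|\lesssim(1+m_Q)\ell(Q)$;
\item $\int_{\Gamma\cap2D_Q}|T-\omega_Q|^2|dz|\lesssim m_Q^2\ell(Q)$;
\item if $m_Q\leq\varepsilon_0$, then $\Gamma\cap D_Q$ lies within distance $Cm_Q\ell(Q)\leq\ell(Q)/2$ of the line $z_Q+\omega_Q\mathbb R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the subscript $Q$. After a similarity, $D$ is the unit disk and $\omega=1$. Take a cut-off function $0\leq\chi\leq1$ that equals $1$ on $2D$, is supported in $3D$, and has $|\nabla\chi|\lesssim1$. Lemma \ref{trace} with $u=\chi$ gives (1).

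The function $v=|e^{i\phi}-1|$ satisfies $v\leq2$ and $|\nabla v|\leq V$. The Sobolev--Poincar\'e inequality gives $\Vert v\Vert_{L_4(3D)}\lesssim m$. By Lemma \ref{trace} with $u=\chi v^2$, the integral in (2) is at most
$$
C\int_{3D}(v^2+vV)\,dm\lesssim\Vert v\Vert_{L_4(3D)}^2+\Vert v\Vert_{L_4(3D)}\Vert V\Vert_{L_{4/3}(3D)}\lesssim m^2 .
$$

Suppose that $m\leq\varepsilon_0$. By (1) and (2),
$$
\eta:=\int_{\Gamma\cap2D}|T-1|\,|dz|\lesssim m,
$$
so we may assume that $\eta<1/10$. If $\sigma$ is a subarc of $\Gamma\cap2D$ oriented from $z$ to $w$, then $w-z=\int_\sigma T\,|dz|$ differs from $|\sigma|$ by at most $\eta$.

Consider a component of $\Gamma\cap2D$ that contains a point $z_0\in D$. It stays within distance $\eta$ of the horizontal line through $z_0$. Its endpoints lie on $\partial(2D)$, and hence their real parts exceed $3/2$ in absolute value. The initial point has real part less than $1+\eta$, and the terminal point has real part greater than $-1-\eta$. Therefore the component meets every vertical line ${\rm Re}\,z=x$ with $|x|<1$.

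The part of $\Gamma\cap2D$ where ${\rm Re}\,T\leq0$ has length at most $\eta$. Choose $x\in(-1,1)$ outside its projection to $\mathbb R$. The vertical chord of $2D$ over $x$ meets $\Gamma$ only transversally. At each crossing, it passes upward from $\Omega^-$ to $\Omega^+$. There cannot be two consecutive crossings of this kind, so there is at most one. Hence the only component of $\Gamma\cap2D$ that meets $D$ is the one through $0$, and it lies within distance $\eta$ of $\mathbb R$. This proves (3).
\end{proof}

We next determine the distribution of the numbers $m_Q$. The weak-type estimate below is the familiar maximal function argument from the work of Rochberg and Semmes \cite{RS}.

\begin{lemma}\label{count}
We have $m_Q\lesssim\sqrt\lambda$ for every $Q\in\mathcal Q$, and
$$
\#\{Q\in\mathcal Q\mid m_Q>t\}\lesssim\frac\lambda{t^2}\quad(t>0),\qquad \sum_{m_Q\leq\varepsilon_0}m_Q^2\lesssim\lambda .
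$$
\end{lemma}

\begin{proof}
The first claim is the H\"older inequality. Let $V^*=(\mathcal M(V^{4/3}))^{3/4}$, where $\mathcal M$ is the uncentered Hardy--Littlewood maximal operator. Then $\Vert V^*\Vert_{L_2}^2\lesssim\lambda$, and
\begin{equation}\label{maximal}
m_Q\leq C\ell(Q)V^*(x)\qquad(x\in D_Q).
\end{equation}
If $m_Q>t$, then $V^*>t/(C\ell(Q))$ on $Q$. Summing over the dyadic side lengths $\ell$, we bound the number of such squares by
$$
\int_{\mathbb C}\ \sum_{\ell>t/(CV^*(x))}\ell^{-2}\,dm(x)\lesssim t^{-2}\Vert V^*\Vert_{L_2}^2 .
$$

If $m_Q\leq\varepsilon_0$, let $U_Q\subset D_Q$ be the disk with center $z_Q+\frac52i\omega_Q\ell(Q)$ and radius $\ell(Q)/2$. By Lemma \ref{local} (3), every point of $U_Q$ has distance between $\ell(Q)$ and $3\ell(Q)$ from $\Gamma$. These disks therefore have bounded overlap. By \eqref{maximal}, $m_Q^2\lesssim\int_{U_Q}(V^*)^2dm$, and the last claim follows by summation.
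\end{proof}

\section{Upper estimates by the Loewner energy}\label{6}

We apply the preceding lemmas to the kernel of the Kerzman--Stein operator. The logarithm in Theorem \ref{theorem20} will count the dyadic ranges of the values $m_Q$.

\begin{theorem}\label{upper}
Let $\Gamma$ be a Weil--Petersson curve and $\lambda=I^L(\Gamma)$. Then
$$
\Vert A_\Gamma\Vert_{\rm HS}^2\lesssim\lambda\log(2+\lambda),\qquad \Vert A_\Gamma\Vert\lesssim\sqrt\lambda .
$$
If $\infty\in\Gamma$, then also $\sum_Q\beta_\Gamma(Q)^2\lesssim\lambda$.
\end{theorem}

\begin{proof}
We first assume that $\Gamma$ is as in Section \ref{5}. By Lemma \ref{local} (3), $\beta_\Gamma(Q)\lesssim\min\{m_Q,1\}$ for $Q\in\mathcal Q$. Lemma \ref{count} then gives $\sum_Q\beta_\Gamma(Q)^2\lesssim\lambda$.

For $Q\in\mathcal Q$, taken half-open, let $A_Q$ be the restriction of the kernel \eqref{kernel} to the pairs with $z\in Q$ and $\ell(Q)/2\leq|z-w|<\ell(Q)$. These sets partition $\Gamma\times\Gamma$ off the diagonal, and
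\begin{equation}\label{piece}
|A_Q(z,w)|\lesssim\ell(Q)^{-1}1_{3Q}(z)1_{3Q}(w).
\end{equation}
We claim that $\Vert A_Q\Vert_{\rm HS}\lesssim m_Q$. For $m_Q>\varepsilon_0$, this follows from \eqref{piece} and Lemma \ref{local} (1). For $m_Q\leq\varepsilon_0$, we use
$$
|e^{i\theta(z,w)}-1|\leq|T(z)-\omega_Q|+|T(w)-\omega_Q|+\frac{2\,|{\rm Im}\,(\overline{\omega_Q}(w-z))|}{|w-z|}.
$$
The last term is at most $Cm_Q$ on the support of $A_Q$ by Lemma \ref{local} (3). Statements (1) and (2) of that lemma now prove the claim.

For $j\geq0$, let $\mathcal Q_j$ consist of the squares with $2^j\varepsilon_0<m_Q\leq2^{j+1}\varepsilon_0$. By Lemma \ref{count}, its cardinality satisfies $N_j\lesssim4^{-j}\lambda$, and it is empty unless $2^j\lesssim\sqrt\lambda$. Thus
$$
\Vert A_\Gamma\Vert_{\rm HS}^2\lesssim\sum_{m_Q\leq\varepsilon_0}m_Q^2+\sum_j4^jN_j\lesssim\lambda\log(2+\lambda).
$$

We turn to the operator norm. The sum of the $A_Q$ with $m_Q\leq\varepsilon_0$ has Hilbert--Schmidt norm at most $C\sqrt\lambda$. For a nonempty $\mathcal Q_j$, put $\psi_Q=\ell(Q)^{-1/2}1_{\Gamma\cap3Q}$. By \eqref{piece}, the kernel of $\sum_{Q\in\mathcal Q_j}A_Q$ is dominated by $C\sum_{Q\in\mathcal Q_j}\psi_Q(z)\psi_Q(w)$. The operator with the latter kernel has, apart from the factor $C$, the same norm as the Gram matrix $(\langle\psi_Q,\psi_R\rangle)_{Q,R\in\mathcal Q_j}$.

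Fix $Q\in\mathcal Q_j$ and $k\in\mathbb Z$. The triples of the dyadic squares of a given size overlap at most nine times, and $|\Gamma\cap3R|\lesssim2^j\ell(R)$ for $R\in\mathcal Q_j$. Hence
$$
\sum_{R\in\mathcal Q_j,\ \ell(R)=2^{-k}\ell(Q)}|\Gamma\cap3Q\cap3R|\lesssim2^j\ell(Q)\min\{1,2^{-k}N_j\}.
$$
It follows that
\begin{align*}
\sum_{R\in\mathcal Q_j}\langle\psi_Q,\psi_R\rangle\,\ell(R)^{1/4}
&\lesssim2^j\ell(Q)^{1/4}\sum_{k\in\mathbb Z}2^{k/4}\min\{1,2^{-k}N_j\}\\
&\lesssim2^jN_j^{1/4}\ell(Q)^{1/4}.
\end{align*}
By the Schur test, the Gram matrix has norm at most $C2^jN_j^{1/4}\lesssim2^{j/2}\lambda^{1/4}$. Summing over $2^j\lesssim\sqrt\lambda$, we obtain $\Vert A_\Gamma\Vert\lesssim\sqrt\lambda$.

By M\"obius invariance, the two estimates for $A_\Gamma$ hold for all analytic curves. Proposition \ref{matrix} and Lemma \ref{approx} extend them to all Weil--Petersson curves.

Finally, let $\Gamma$ be a Weil--Petersson curve through $\infty$. Apply Lemma \ref{approx} to a bounded M\"obius image of $\Gamma$ and map the approximating curves back. After moving them by M\"obius transformations that tend to the identity, we obtain analytic curves $\Gamma_n$ through $\infty$. They converge to $\Gamma$ in the sphere and satisfy $I^L(\Gamma_n)\leq\lambda$. Since $3Q$ is open, $\beta_\Gamma(Q)\leq\liminf_n\beta_{\Gamma_n}(Q)$ for every $Q$. Fatou's lemma gives the remaining estimate.
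\end{proof}

Together with \eqref{HS}, Proposition \ref{matrix}, and Corollary \ref{explicit}, this proves all the inequalities in Theorems \ref{theorem20} and \ref{theorem30} and the first inequality in Theorem \ref{theorem40}.

\section{The Dirichlet principle and the $\beta$-numbers}\label{7}

We prove the second inequality in Theorem \ref{theorem40} by constructing a competitor for the harmonic function $\phi$ from the directions of approximating lines. Here $\Gamma$ is an arbitrary Jordan curve through $\infty$. Let $\Omega$ be either complementary domain, let $h:\Omega\to\mathbb H^+$ be a conformal map fixing $\infty$, and put $\phi=-\arg h'$ and $\delta(x)={\rm dist}(x,\Gamma)$. By the Koebe distortion theorem,
\begin{equation}\label{koebe}
|\nabla\phi|\leq4/\delta\quad\text{on }\Omega .
\end{equation}

We write $D(z,r)$ for an open disk. For $z\in\Gamma$ and $r>0$, set
$$
e(z,r)=\frac1r\sum_R\beta_\Gamma(R)^2\ell(R),
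$$
where $R$ runs over the dyadic squares such that $\ell(R)<4r$ and $3R$ meets $\overline D(z,r)$.

\begin{lemma}\label{excess}
The set $\Gamma\cap\overline D(z,r)$ lies within distance $Cr\sqrt{e(z,r)}$ of a line. Every subarc $\sigma$ of this set, with endpoints $a$ and $b$, satisfies $|\sigma|-|a-b|\lesssim re(z,r)$.
\end{lemma}

\begin{proof}
Take the dyadic square $R_0\ni z$ with $2r\leq\ell(R_0)<4r$. Then $\overline D(z,r)\subset3R_0$ and $\beta_\Gamma(R_0)^2\leq e(z,r)$, which gives the first claim.

We apply Proposition \ref{TST} to $\sigma$. The squares with $\ell(R)<4r$ contribute at most $re(z,r)$. At each larger scale, only boundedly many triples meet $\sigma$, and $\beta_\sigma(R)\ell(R)\leq\beta_\Gamma(R_0)\ell(R_0)$ for them. These squares contribute at most $Cr\beta_\Gamma(R_0)^2$ in total.
\end{proof}

For $x\in\Omega$, choose a nearest point $z_x\in\Gamma$, and write $e_K(x)=e(z_x,K\delta(x))$ for $K\geq6$. Let $L_x$ be a line that minimizes the maximal distance from the points of $\Gamma\cap\overline D(x,5\delta(x))$ to it. By Lemma \ref{excess}, this distance is at most $CK\delta(x)\sqrt{e_K(x)}$. The angle of $L_x$ with the real axis is defined modulo $\pi$. Let $\alpha(x)$ be a value of this angle nearest to $\phi(x)$, so that $|\alpha(x)-\phi(x)|\leq\pi/2$.

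\begin{lemma}\label{flat}
For every $\eta>0$, there are $K\geq6$ and $\varepsilon>0$, depending only on $\eta$, such that $e_K(x)\leq\varepsilon$ implies $|\phi-\alpha(x)|\leq\eta$ on $D(x,\frac34\delta(x))$.
\end{lemma}

\begin{proof}
Otherwise, there are counterexamples $(\Gamma_n,\Omega_n,h_n,x_n)$ with $K=n$ and $\varepsilon=n^{-3}$. After applying Lemma \ref{excess}, we normalize by a similarity so that $x_n=i$ and $z_{x_n}=0$. Then $\Gamma_n\cap\overline D(0,n)$ lies in a strip of width $o(1)$ about a line through $0$. The length of each of its subarcs exceeds the distance between the endpoints by $o(1)$, uniformly.

We call a component of $\Gamma_n\cap D(0,n)$ a strand if it meets $D(0,n/2)$. A strand has length at least $n$, so its endpoints lie at opposite ends of the strip. The strand through $0$ avoids $D(i,1)$. Hence the central lines of the strips converge to $\mathbb R$, and so do the lines $L_{x_n}$. Every compact subset of $\mathbb H^+$ is eventually contained in $\Omega_n$. By the Harnack principle, we may assume that $u_n={\rm Im}\,h_n/{\rm Im}\,h_n(i)$ converges locally uniformly to a positive harmonic function $u$ on $\mathbb H^+$ with $u(i)=1$. We will show that $u$ vanishes on $\mathbb R$.

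Each strand divides $D(0,n)$ into an upper side, which contains $i$, and a lower side. If a strand $\sigma'$ lies on the upper side of a strand $\sigma$, then $\sigma$ lies on the lower side of $\sigma'$. Indeed, the union of $\sigma$ and its lower side is connected, avoids $\sigma'$, and contains the part of the disk below the strip.

Fix $\rho>2$. Follow the circle $|w|=\rho$ from $i\rho$ in both directions up to its first points $q_n^\pm$ on $\Gamma_n$. Then $q_n^\pm\to\pm\rho$. If these points were on different strands, each of the two strands would lie on the upper side of the other, which is impossible. The arc of $\Gamma_n$ between them is therefore contained in one strand. Its length is $2\rho+o(1)$, and its constant-speed parametrization converges uniformly to that of $[-\rho,\rho]$.

This arc and the circular crosscut bound a Jordan domain $U_n\subset\Omega_n$. The boundaries $\partial U_n$ converge uniformly, as parametrized curves, to the boundary of the half-disk $U=D(0,\rho)\cap\mathbb H^+$. By Rad\'o's theorem (see \cite[Theorem 2.11]{Po}), the conformal maps $f_n:U\to U_n$ with $f_n(i)=i$ and $f_n'(i)>0$ converge to the identity uniformly on $\overline U$. For large $n$, the positive harmonic functions $u_n\circ f_n$ vanish continuously on $[-\rho+1,\rho-1]$. By the Poisson representation in $U$, their limit $u$ vanishes continuously on the interior of this interval.

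Since $\rho$ is arbitrary, $u(w)={\rm Im}\,w$. Hence $h_n'/{\rm Im}\,h_n(i)=2i\partial u_n\to1$ locally uniformly, and $e^{i\phi_n}\to1$ uniformly on $D(i,3/4)$. As $L_{x_n}\to\mathbb R$, this contradicts the choice of the counterexamples.
\end{proof}

\begin{theorem}\label{lower}
Every Jordan curve $\Gamma$ through $\infty$ satisfies $I^L(\Gamma)\lesssim\sum_Q\beta_\Gamma(Q)^2$.
\end{theorem}

\begin{proof}
We assume that the sum is finite and estimate $\int_\Omega|\nabla\phi|^2dm$. Take a Whitney decomposition of $\Omega$ into squares $W$ with centers $x_W$. Let $\{\chi_W\}$ be an associated smooth partition of unity. We may arrange that the supports have bounded overlap, that $\chi_W$ is supported in $D(x_W,\frac34\delta(x_W))$, and that $|\nabla\chi_W|\lesssim1/\ell(W)$.

A dyadic square $R$ occurs in $e_K(x_W)$ only if $\ell(R)\lesssim K\ell(W)$. For each value of $\ell(W)$, the number of such $W$ is bounded in terms of $K$. Summing a geometric series gives
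\begin{equation}\label{sume}
\sum_We_K(x_W)\leq C_K\sum_R\beta_\Gamma(R)^2
\end{equation}
for every $K\geq6$, where $C_K$ depends only on $K$.

Fix $K$ and $\varepsilon$ from Lemma \ref{flat} for $\eta=1/2$, and write $\alpha_W=\alpha(x_W)$ and $e_W=e_K(x_W)$. We claim that
\begin{equation}\label{neighbor}
|\alpha_W-\alpha_{W'}|^2\lesssim e_W+e_{W'}
\end{equation}
whenever the supports of $\chi_W$ and $\chi_{W'}$ have a common point $y$. The left side is bounded by \eqref{koebe}, so we may assume that $e_W,e_{W'}\leq\varepsilon$. Lemma \ref{flat} at $y$ then gives $|\alpha_W-\alpha_{W'}|\leq1$. Thus this difference is the acute angle between $L_{x_W}$ and $L_{x_{W'}}$.

Since $\Gamma$ is connected and unbounded, $\Gamma\cap\overline D(y,2\delta(y))$ contains two points at distance $\delta(y)$ from each other. They lie in both disks used to define these lines. Hence they are within distance $C\delta(y)(\sqrt{e_W}+\sqrt{e_{W'}})$ of both lines, and \eqref{neighbor} follows.

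Set $\widetilde\phi=\sum_W\alpha_W\chi_W$. By \eqref{neighbor} and \eqref{sume},
$$
\int_\Omega|\nabla\widetilde\phi|^2dm\lesssim\sum_We_W\lesssim\sum_R\beta_\Gamma(R)^2 .
$$
Let $v=\widetilde\phi-\phi=\sum_W\chi_W(\alpha_W-\phi)$. For any $\eta>0$, estimate \eqref{sume} with the corresponding $K$ shows that Lemma \ref{flat} applies to all but finitely many $x_W$. Therefore $X_\eta=\{|v|>\eta\}$ is relatively compact in $\Omega$.

We test the harmonic function $\phi$ against the compactly supported Lipschitz function ${\rm sgn}(v)(|v|-\eta)_+$. This gives $\int_{X_\eta}\nabla\phi\cdot\nabla v\,dm=0$, and hence
$$
\int_{X_\eta}|\nabla\phi|^2dm\leq\int_{X_\eta}|\nabla\widetilde\phi|^2dm .
$$
Let $\eta\to0$. Since $\nabla\phi=\nabla\widetilde\phi$ almost everywhere on $\{v=0\}$, we obtain $\int_\Omega|\nabla\phi|^2dm\leq\int_\Omega|\nabla\widetilde\phi|^2dm$. Applying this to both complementary domains proves the theorem.
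\end{proof}

This completes the proof of Theorem \ref{theorem40}.

\section{Optimality of the estimates}\label{8}

It remains to verify the optimality statements in Theorems \ref{theorem20} and \ref{theorem30}. Ellipses are extremal for small energy, and curves that fill a square evenly are extremal for large energy.

\begin{proposition}\label{ellipse}
For the ellipses $\Gamma$ given by $g(w)=w+c/w$, we have $I^L(\Gamma)\to0$ as $c\to+0$, and
$$
\frac{I^L(\Gamma)}{E(\Gamma)-4}\to\frac6{\pi^2},\qquad \frac{\log\Vert P_\Gamma^\pm\Vert}{I^L(\Gamma)}\to\frac1{96}.
$$
\end{proposition}

\begin{proof}
Here $G$ is diagonal with entries $c^k$, so $I^L(\Gamma)=12c^2+O(c^4)$. The first limit follows from Corollary \ref{explicit}. By \eqref{fermion} and \eqref{Phi}, $b_{10}=c/2$. Proposition \ref{matrix} gives $\Vert P_\Gamma^\pm\Vert^2\geq1+c^2/4$, and Corollary \ref{explicit} gives the matching upper bound.
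\end{proof}

For a large even integer $n$, consider the vertical segments $\sigma_k=k+i[0,n]$ for $1\leq k\leq2n$. Join $\sigma_k$ to $\sigma_{k+1}$ by a semicircle of diameter $1$, above the segments for odd $k$ and below them for even $k$. Join the two free ends $1$ and $2n$ by quarter circles of radius $1$ to the horizontal rays $(-\infty,0]-i$ and $[2n+1,\infty)-i$. The result is a continuously differentiable chord-arc curve $\Gamma_n$ through $\infty$, with curvature at most $2$.

\begin{proposition}\label{serpentine}
As $n\to\infty$,
$$
I^L(\Gamma_n)\asymp n^2,\qquad E(\Gamma_n)\asymp n^2\log n,\qquad \Vert P_{\Gamma_n}^\pm\Vert\asymp n .
$$
\end{proposition}

\begin{proof}
We first estimate the $\beta$-numbers of squares of side length $\ell$. For $\ell\leq1/100$, they are at most $C\ell$, and they vanish unless $3Q$ meets a circular arc. There are $O(n/\ell)$ such squares. For $1/100<\ell\leq n$, they are bounded, and only $O(n^2/\ell^2)$ of them are nonzero. For $\ell>n$, they are at most $Cn/\ell$, and only boundedly many are nonzero. Theorem \ref{lower} thus gives $I^L(\Gamma_n)\lesssim n^2$.

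Let $z\in\sigma_k$ and $w\in\sigma_{k+d}$, where $d\leq n/4$ is odd. These segments have opposite orientations, so $T(z)T(w)=1$ and
$$
\frac{1-\cos\theta(z,w)}{|z-w|^2}=\frac{2({\rm Im}\,(w-z))^2}{|w-z|^4}.
$$
The pairs with $d\leq{\rm Im}\,(w-z)\leq2d$ contribute at least $n/(Cd)$ to \eqref{cosine}. Summing over $1\leq k\leq n$ and over $d$, we obtain $E(\Gamma_n)\gtrsim n^2\log n$.

Finally, let $X$ be the union of the $\sigma_k$ with $k\leq n/2$, and let $Y$ be the union of those with $k>3n/2$. Both have length $n^2/2$. For $u=\overline T1_X$ and $z\in Y$,
$$
{\rm Re}\,(\mathcal H_{\Gamma_n}u)(z)=\frac1\pi\int_X\frac{{\rm Re}\,(z-w)}{|z-w|^2}\,|dw|\gtrsim n .
$$
Hence $\Vert\mathcal H_{\Gamma_n}\Vert\gtrsim n$ and $\Vert P_{\Gamma_n}^\pm\Vert\gtrsim n$. The three opposite inequalities now follow from Theorem \ref{upper}, together with \eqref{HS} and Proposition \ref{matrix}.
\end{proof}

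Propositions \ref{ellipse} and \ref{serpentine} complete the proofs of Theorems \ref{theorem20} and \ref{theorem30}.

\end{document}
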